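\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Undecidability of Scaling Laws for Finitely Many Wells]{On the Undecidability of Scaling Laws for Finitely Many Wells with Displacement Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the scaling law of a singularly perturbed multi-well energy cannot be computed from the wells and the boundary data. To any computer program we associate finitely many rational $3\times3$ wells and a sequence of affine data. If the program accepts the input $k$ after $T$ steps, the $k$-th datum is a laminate of order comparable to $T$, and its energy decays with an exponent comparable to $1/T$. If the program runs forever, the energy decays more slowly than any power. If it rejects, the energy does not decay. In particular, there is a finite set of matrices whose lamination convex, rank-one convex and quasiconvex hulls are all undecidable.
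\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Scaling laws for singularly perturbed multi-well energies measure how complicated a microstructure has to be. For the cubic-to-tetragonal transformation, R\"uland and Tribuzio \cite{RT23} proved the lower bounds $\epsilon^{2/3}$ and $\epsilon^{1/2}$ for displacement data which are laminates of order one and two. Together with their results for models without gauges \cite{RT21,RT22}, this suggests a general procedure: decide whether the wells can accommodate the datum, find its order of lamination, and read off the scaling law.

We show that no such procedure exists, even for one fixed finite set of wells in three dimensions. The link between order and exponent survives: in our examples the exponent is comparable to the reciprocal of the order. The order itself, however, is comparable to the running time of an arbitrary program.

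\subsection{The model}
Let $\Omega=(0,1)^n$ and let $K\subset\R^{n\times n}$ be compact. For $F\in\R^{n\times n}$ and $\epsilon>0$ we set
\begin{equation}\label{eq:energy}
E_\epsilon(F):=\inf\Big\{\int_\Omega|\nabla u-\chi|^2dx+\epsilon|D\chi|(\Omega):\ u\in Fx+H^1_0(\Omega;\R^n),\ \chi\in BV(\Omega;K)\Big\}.
\end{equation}
The first term is the elastic energy and the second the surface energy. The lamination convex, rank-one convex and quasiconvex hulls $K^{lc}\subset K^{rc}\subset K^{qc}$ are recalled in Definition \ref{defi:hulls}. One has $E_\epsilon(F)\to0$ as $\epsilon\to0$ if and only if $F\in K^{qc}$.

Our model of computation is the \emph{register machine} \cite{Min67}. It has counters $c_1,\dots,c_r\in\N_0$ and finitely many states. Two of the states, \emph{accept} and \emph{reject}, are halting. Every other state, including the initial state $q_0$, carries an instruction of one of two forms:
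\begin{itemize}
\item increase $c_i$ by one and go to $q'$;
\item if $c_i>0$, decrease $c_i$ by one and go to $q'$; otherwise go to $q''$.
\end{itemize}
On the input $k$ the machine starts with the counters $(k,0,\dots,0)$. We assume that it sets all counters to zero before it accepts. Such machines can simulate any Turing machine.

\subsection{Scaling bounds}
Our main result turns the behaviour of a machine into a scaling law.

\begin{thm}\label{thm:main}
For every register machine there exist a finite set $K\subset\Q^{3\times3}$, a polynomial curve $F:\R\to\R^{3\times3}$ with rational coefficients and a constant $C>1$ such that the following holds for $F_k:=F(2^{-k})$, $k\in\N_0$.
\begin{itemize}
\item[(i)] If the machine accepts $k$ after $T$ steps, then $F_k$ is a laminate of order between $T/C$ and $CT$, and for all sufficiently small $\epsilon$
\[
\epsilon^{\frac{C}{T}}\le E_\epsilon(F_k)\le\epsilon^{\frac1{CT}}.
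\]
\item[(ii)] If the machine does not halt on $k$, then $F_k\in K^{rc}\setminus K^{lc}$ and $E_\epsilon(F_k)\to0$. For every $a>0$ we have $E_\epsilon(F_k)\ge\epsilon^a$ for all sufficiently small $\epsilon$.
\item[(iii)] If the machine rejects $k$, then $F_k\notin K^{qc}$ and $\inf_{\epsilon>0}E_\epsilon(F_k)>0$.
\end{itemize}
\end{thm}

The wells depend on the machine but not on the input. All lower bounds are ansatz-free.

The mechanism is as follows. Four matrix entries, the \emph{control}, travel along a copy of the flow chart of the machine. As in the Tartar square, each step deposits a fixed fraction of the volume in the wells and passes the rest on. Two further entries, the \emph{register}, hold the counters and undergo a prescribed linear map in each step. The register lies on a strictly convex curve, so a mixture of different computations cannot imitate the correct one.

\subsection{Undecidability and gauge invariances}
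For a suitable machine Theorem \ref{thm:main} has the following consequences.

\begin{thm}\label{thm:undec}
There exist a finite set $K\subset\Q^{3\times3}$ and a curve $F$ as above with the following properties.
\begin{itemize}
\item[(i)] For each of the hulls $K^{lc}$, $K^{rc}$, $K^{qc}$, no algorithm decides whether a given rational matrix belongs to it. None of these hulls is semialgebraic.
\item[(ii)] No algorithm decides, for a given rational matrix in $K^{qc}$, whether its energy is $O(\epsilon^a)$ for some $a>0$.
\item[(iii)] For every computable $\Phi:\N\to\N$ there are infinitely many $k$ such that $F_k$ is a laminate of finite order and yet $E_\epsilon(F_k)\ge\epsilon^{1/\Phi(k)}$ for all sufficiently small $\epsilon$.
\end{itemize}
\end{thm}

These results persist under frame indifference, at the price of a higher dimension. For $A\in\R^{3\times3}$ let $\widehat A:=\left(\begin{smallmatrix}Id&A\\0&Id\end{smallmatrix}\right)\in\R^{6\times6}$.

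\begin{thm}\label{thm:frame}
Theorems \ref{thm:main} and \ref{thm:undec} remain true in dimension $n=6$ if $K$ and $F$ are replaced by $\bigcup_{A\in K}SO(6)\widehat A$ and $\widehat F$.
\end{thm}

Our wells are numerous and do not come from a crystallographic transformation. We do not treat planar problems, linearized elasticity, or frame indifference in three dimensions.

\subsection{Relation to the results in the literature}
The study of scaling laws for martensitic microstructure goes back to Kohn and M\"uller \cite{KM94}. For first order laminates we refer to \cite{CO09} and, in general domains, to \cite{CM26}. Second order laminates are treated in \cite{Lor01,RT23,HMR26}. Laminates of any prescribed order appear in \cite{RT21}, where the set of wells grows with the order. The Tartar square requires laminates of infinite order and has a subalgebraic law \cite{RT22,Mac26}. Each of these works determines or bounds the law of a specific model. Theorem \ref{thm:main} shows that a single finite model can contain all three regimes, with exponents which accumulate at zero in a non-computable way.

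The computation of semiconvex hulls of finite sets is a long-standing problem, see \cite{KMS03}. The positive results concern small spaces of matrices. They include separately convex hulls \cite{MP98}, directional convexity in the plane \cite{FM09}, a criterion for the rank-one convex hull in $\R^{2\times2}$ to be non-trivial \cite{Sze05}, and the three-dimensional setting of \cite{AG18}. Theorem \ref{thm:undec} excludes a general algorithm in $\R^{3\times3}$. We are not aware of an earlier undecidability result for these hulls or for scaling laws. Related in spirit are the undecidability of the spectral gap \cite{CPW15} and the Turing complete Euler flows of \cite{CMPP21}.

On diagonal matrices rank-one convexity implies quasiconvexity \cite{Mu99a}. Our wells lie in a subspace which contains \v Sver\'ak's counterexample \cite{Sv92}, so the lower bounds do not follow from an analysis of laminates.

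Several ingredients are borrowed. Storing counters as exponents of primes is due to Minsky \cite{Min67}. Products of convex functions are a standard tool in separate convexity and bi-convexity, cf.\ \cite{AH86,MP98}. Our maximum principle is modelled on the locality of rank-one convex hulls \cite{MP98,Kir03}, and its proof uses space-time Brownian martingales as in \cite{BM03}. The gain of one power of the energy per lamination step is a real-space counterpart of the frequency localization in \cite{RT21,RT23}.

\subsection{Outline of the article}
Section \ref{sec:prelim} fixes the notation and constructs the wells. Section \ref{sec:lower} shows that a microstructure of small energy has to follow the computation. Section \ref{sec:upper} contains the laminate constructions and completes the proofs of the three theorems.

\section{Notation and Preliminaries}\label{sec:prelim}

\begin{defi}\label{defi:hulls}
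Let $K^{(0)}:=K$, and let $K^{(j)}$ be the union of all segments $[A,B]$ with $A,B\in K^{(j-1)}$ and $\operatorname{rank}(A-B)\le1$. The elements of $K^{(j)}\setminus K^{(j-1)}$ are the \emph{laminates of order $j$}, and $K^{lc}:=\bigcup_jK^{(j)}$. A matrix $F$ belongs to $K^{rc}$ if $\psi(F)\le\max_K\psi$ for all rank-one convex $\psi$. It belongs to $K^{qc}$ if the elastic energy in \eqref{eq:energy} has infimum zero.
\end{defi}

We refer to \cite{Mu99b} for the equivalent descriptions of $K^{qc}$ and for the inclusions between the hulls. Our wells lie in the space $V$ of the matrices
\[
[\alpha,\beta,y]:=\begin{pmatrix}\alpha_1&y_1&y_2\\ \alpha_2&0&0\\0&\beta_1&\beta_2\end{pmatrix},\qquad\alpha,\beta,y\in\R^2.
\]
We regard $\alpha,\beta,y$ as linear functions on $V$. We call $(\alpha,\beta)$ the \emph{control}, $\alpha_2$ the \emph{height} and $y$ the \emph{register}.

\subsection{Circuits and their wells}
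\begin{defi}
A \emph{circuit} is a finite directed graph, possibly with loops and multiple arcs. Each vertex is an \emph{OR vertex} (at least one outgoing arc), an \emph{AND vertex} (exactly two outgoing arcs) or \emph{terminal} (no outgoing arc). Each arc carries a matrix $L\in\Q^{2\times2}$, and each terminal vertex $v$ carries a register $y_v\in\Q^2$.

A circuit is \emph{reduced} if it has no loops, multiple arcs or $2$-cycles, if all in- and out-degrees are at most two, and if both successors of any vertex of out-degree two have in-degree one. Two such successors are called \emph{siblings}.
\end{defi}

Consider a reduced circuit. Choose distinct rational points $\alpha_v$ on the unit circle, one for each vertex, such that two of them have the same height exactly if the vertices are siblings. Choose also distinct rational points $\beta_v$ on the unit circle. For non-terminal $v$ let $S_v$ be the convex hull of the points $\alpha_w$, where $w$ runs over the successors of $v$. This is a point or a horizontal segment, and its height differs from that of $\alpha_v$.

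Let $\theta_0\in(0,1)$ and $\theta_{vw}\in(0,\theta_0]$. We define points $\hat a$ and $\hat\beta_{vw}$ slightly outside the unit circle by
\begin{equation}\label{eq:hats}
\alpha_v=(1-\theta_0)\hat a+\theta_0a,\qquad\beta_v=(1-\theta_{vw})\hat\beta_{vw}+\theta_{vw}\beta_w.
\end{equation}
Here $a$ runs over the points $\alpha_w\in S_v$ if $v$ is an OR vertex, and $a$ is the midpoint of $S_v$ if $v$ is an AND vertex. Let $\hat S_v$ be the set of the resulting points $\hat a$, and $\hat S_v:=\emptyset$ for terminal $v$. We fix rational numbers $\theta_0,\eta_0>0$, independent of the $\theta_{vw}$, so small that for all $u\ne v$
\begin{equation}\label{eq:corner}
\alpha_v\cdot\alpha\le1-\eta_0\ \text{ for }\alpha\in\{\alpha_u\}\cup\hat S_u,\qquad
\beta_v\cdot\beta\le1-\eta_0\ \text{ for }\beta\in\{\beta_u\}\cup\{\hat\beta_{uw}\}_w.
\end{equation}

We call $L$ \emph{$n$-elementary} if $L=Id+n\otimes m$ for some $m\in\R^2$. The reduced circuit is \emph{adapted} if each matrix $L_{vw}$ is $(\beta_w-\beta_v)$-elementary and $\theta_{vw}:=\det L_{vw}\in(0,\theta_0]$. In this case $L_{vw}$ multiplies $\beta_w-\beta_v$ by $\theta_{vw}$ and fixes a rational vector $e_{vw}$ which is linearly independent of $\beta_w-\beta_v$.

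Given a rational $R>0$, the set $K$ of \emph{wells} of an adapted circuit consists of the matrices
\begin{equation}\label{eq:wells}
\begin{aligned}
&[\hat a,\beta_v,y]&&\text{for }\hat a\in\hat S_v,\ y\in\{-R,R\}^2,\\
&[\alpha_w,\hat\beta_{vw},\pm Re_{vw}]&&\text{for each arc }vw,\\
&[\alpha_v,\beta_v,y_v]&&\text{for each terminal }v.
\end{aligned}
\end{equation}

Any circuit with small determinants can be brought into this form.

\begin{lem}\label{lem:refine}
Given a circuit, there is $\delta_0>0$, depending only on its graph, with the following property. If $0<\det L\le\delta_0$ on all arcs, the circuit can be refined to an adapted reduced circuit by inserting OR vertices. Each original arc becomes a path through inserted vertices, and its matrix is the ordered product of the matrices along that path. There are no other paths between original vertices through inserted ones, and the paths leaving an AND vertex do not branch.
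\end{lem}

\begin{proof}
\emph{Step 1: The graph.} Let the outgoing arcs of each OR vertex start from the leaves of a binary tree rooted at that vertex. Merge the incoming arcs of each vertex through another binary tree. Then subdivide each original arc into four \emph{private} arcs. The new graph is reduced, and we choose $\alpha_v,\beta_v,\theta_0$ for it. To all tree arcs we assign elementary matrices with determinant $\theta_0$.

For each original arc it remains to write a given rational matrix $S$ as a product $L_1L_2L_3L_4$, where $L_i$ is $n_i$-elementary and the $n_i$ are the directions of the private arcs. If $\delta_0$ is small, then $0<\det S\le\theta_0^4$. Consecutive directions are linearly independent, since three distinct points of a circle are not collinear.

\emph{Step 2: The factorization.} We take $\det L_2=\det L_3=\det L_4=\theta_0$ and use coordinates with respect to $(n_1,n_2)$. The vector $L_4^{-1}n_3$ can be any point of $n_3+\Q n_4$. We choose it so that $SL_4^{-1}n_3$ has a non-zero second coordinate. Likewise $L_3^{-1}n_2$ can be any point of $n_2+\Q n_3$, so we can arrange that $S':=SL_4^{-1}L_3^{-1}$ satisfies $S'_{22}=\theta_0$. Then
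\[
S'=\begin{pmatrix}\theta&S'_{12}/\theta_0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\S'_{21}&\theta_0\end{pmatrix},\qquad\theta=\frac{\det S}{\theta_0^3}\in(0,\theta_0],
\]
and the two factors are $n_1$- and $n_2$-elementary.
\end{proof}

\subsection{The circuit of a register machine}\label{sec:machine}
Let $2=p_1<\dots<p_r$ be primes and $I:=\{1,\dots,r\}$. We encode the counters by $\xi=\prod_ip_i^{-c_i}\in(0,1]$. The circuit has the following vertices, and each of its arcs is labelled by a \emph{multiplier} $\mu>0$.
\begin{itemize}
\item The \emph{states} of the machine. The two halting states are terminal and the others are OR vertices.
\item One further terminal vertex $o$.
\item For each $J\subset I$ a \emph{tester} $t_J$. This is an OR vertex with a loop of multiplier $p_i$ for each $i\in J$ and an arc of multiplier $1$ to $o$.
\item The \emph{transitions}. A state $q$ which increases $c_i$ has the single transition $(q',1/p_i,I)$. A state $q$ with an instruction of the second form has the two transitions $(q',p_i,I)$ and $(q'',1,I\setminus\{i\})$. A transition $(q^*,\mu,J)$ of $q$ is an AND vertex. It receives an arc of multiplier $1$ from $q$ and sends arcs of multiplier $\mu$ to $q^*$ and to $t_J$.
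\end{itemize}
Let $\Xi_J:=\{\prod_{i\in J}p_i^{-c_i}:c_i\in\N_0\}$. By unique factorization we have, for every $\xi\in\Xi_I$:
\begin{equation}\label{eq:correct}
\text{a transition $(q^*,\mu,J)$ of $q$ is the one taken by the machine if and only if $\mu\xi\in\Xi_J$.}
\end{equation}

For an integer $d\ge2$ put $Y(\xi):=(d\xi^{d-1},(1-d)\xi^d)$ and $D_\mu:=\mu^{-d}\diag(\mu,1)$. For $\xi,\xi'>0$ we have
\begin{equation}\label{eq:curve}
D_\mu Y(\mu\xi)=Y(\xi),\qquad(\xi,1)\cdot Y(\xi')\le\xi^d\ \text{ with equality exactly if }\xi=\xi'.
\end{equation}
An arc with multiplier $\mu$ carries the matrix $cD_\mu$, where $c=1$ on the loops of the testers and $c=\vartheta$ on all other arcs. We first choose $d$ large and then $\vartheta\in\Q\cap(0,1)$ small, so that
\[
\det(cD_\mu)=c^2\mu^{1-2d}\le\delta_0\quad\text{and}\quad c\mu^{-d}<1\quad\text{on all arcs.}
\]
Set $\omega_v:=1$ on states, $\omega_v:=\vartheta^{-1}$ on transitions, $\omega_v:=2\vartheta^{-2}-1$ on testers, and $\omega_o:=\vartheta^{-1}(2\vartheta^{-2}-1)$. Then
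\begin{equation}\label{eq:omega}
\omega_v=c\,\omega_w\ \text{ on each arc leaving an OR vertex},\qquad\omega_v=\tfrac12\sum_{v\to w}c\,\omega_w\ \text{ at each AND vertex}.
\end{equation}
The terminal registers are $y_v:=\omega_vY(1)$ for $o$ and for the accepting state, and $y_v:=0$ for the rejecting state.

We apply Lemma \ref{lem:refine}, define $K$ by \eqref{eq:wells} and set
\[
F(\xi):=[\alpha_{q_0},\beta_{q_0},Y(\xi)].
\]
The lower bounds hold for every $R$, which will be fixed in Section \ref{sec:upper}.

\section{The Lower Bound: Gaussian Localization}\label{sec:lower}

We study local averages of the phase indicator. We first locate their controls and then bound their registers one lamination step at a time. Different steps require averaging windows of different shapes. Until Section \ref{sec:run}, $K$ denotes the wells of an arbitrary adapted reduced circuit.

\subsection{Gaussian averages}
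Write $x=(x_1,x')$. We use covariance matrices $\Sigma=\diag(\kappa_1,\Sigma')$ with $\kappa_1>0$ and $\Sigma'\in\R^{2\times2}$ positive definite, and denote the centred Gaussian density by $\gamma_\Sigma$.

A \emph{configuration} is a pair $\chi:\R^3\to K$, $f\in L^2_{loc}(\R^3;\R^{3\times3})$ such that $\chi+f$ is a gradient and both fields are periodic with respect to some common lattice. For $N\in\N_0$ its \emph{size} is
\[
s_N(\chi,f):=\inf_{\delta>0}\Big(\delta+\delta^{-4}\int|f|^2\gamma_\Sigma\,dx+\delta^N\int\gamma_\Sigma\,d|D\chi|\Big).
\]
We define $s_\infty$ by omitting the last term, and put $\infty-1:=\infty$. We introduce three families of sets.
\begin{itemize}
\item $H_N(\Sigma)$ is the set of limits of $\int\chi_j\gamma_\Sigma\,dx$ along sequences with $s_N(\chi_j,f_j)\to0$.
\item $H^*_N(\Sigma')$ is the set of limits of sequences $A_j\in H_N(\diag(\kappa^{(j)},\Sigma'))$ with $\kappa^{(j)}\to\infty$.
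\item $G_N$ is the set of matrices $A$ for which there is a sequence with $s_N(\chi_j,f_j)\to0$ and $\chi_j\overset{*}{\rightharpoonup}A$ in $L^\infty$.
\end{itemize}
The set $G_N$ does not depend on $\Sigma$. Indeed, $\gamma_{\lambda^2\tilde\Sigma}\le C\gamma_\Sigma$ for small $\lambda$, and a fixed dilation preserves constant weak limits. Hence $G_N$ is contained in every $H_N(\Sigma)$ and every $H^*_N(\Sigma')$. All these sets increase with $N$, and by a diagonal argument they are compact subsets of $\conv K\subset V$. Compactness in $BV$ gives $G_0=K$.

\begin{lem}\label{lem:energy}
Let $(u_j,\chi_j)$ be competitors in \eqref{eq:energy} with datum $F$. If their elastic energies tend to zero, then $F\in G_\infty$. If their elastic energies are at most $C\epsilon_j^a$ and $|D\chi_j|(\Omega)\le C/\epsilon_j$, where $\epsilon_j\to0$, then $F\in G_N$ for all $N>5/a$.
\end{lem}

\begin{proof}
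Extend $u_j-Fx$ and $\chi_j$ periodically, rescale to the period $1/l_j$ with $l_j\to\infty$, and put $f_j=\nabla u_j-\chi_j$. Then $\chi_j\overset{*}{\rightharpoonup}F$, which proves the first claim. For the second, take $l_j=|\log\epsilon_j|$ and $\delta=\epsilon_j^{a/5}$. The size is then at most $C(\epsilon_j^{a/5}+l_j\epsilon_j^{Na/5-1})$.
\end{proof}

Given a configuration, let $(B_t)_{t\in[0,1]}$ be a Brownian motion with covariance $\Sigma$ and $B_0=0$. Put $U_t:=\chi*\gamma_{(1-t)\Sigma}$ and $W_t:=f*\gamma_{(1-t)\Sigma}$. Then $M_t:=U_t(B_t)$ and $m_t:=W_t(B_t)$ are continuous $L^2$-martingales which end at $\chi(B_1)$ and $f(B_1)$.

For $t<1$ consider the rescaled configuration
\[
(\chi^t,f^t)(x):=(\chi,f)(B_t+\sqrt{1-t}\,x).
\]
The Gaussian mean of $\chi^t$ is $M_t$. Moreover,
\begin{equation}\label{eq:mart}
\int|f^t|^2\gamma_\Sigma\,dx\quad\text{and}\quad\frac1{\sqrt{1-t}}\int\gamma_\Sigma\,d|D\chi^t|\quad\text{are martingales,}
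\end{equation}
the second one whenever $\chi\in BV_{loc}$.

The first derivatives of a smooth $V$-valued gradient field satisfy the linear relations
\begin{equation}\label{eq:compat}
\p_1\beta=0,\qquad\nabla'\alpha_2=0,\qquad\nabla'\alpha_1=\p_1y,\qquad\nabla'y\text{ and }\nabla'\beta\text{ are symmetric}.
\end{equation}
As $U_t+W_t$ is a gradient, $U_t$ satisfies these relations up to errors $O(|\nabla W_t|)$. We take derivatives along orthonormal eigenvectors of $\Sigma$, with eigenvalues $\kappa_i$. A function $\psi\in C^2(V)$ is called \emph{$\Sigma$-convex} if
\[
\sum_{i=1}^3\kappa_iD^2\psi(A)[\p_iA,\p_iA]>0
\]
for all $A\in\conv K$ and all non-zero triples $(\p_1A,\p_2A,\p_3A)\in V^3$ which satisfy \eqref{eq:compat}.

We say that a compact set $H\subset\conv K$ \emph{obeys the maximum principle for $\psi$} if, for all open $D\subset V$ and all affine $\ell$,
\[
\sup_{H\cap D}(\psi+\ell)\le\sup_{(H\cap\p D)\cup(K\cap\overline D)}(\psi+\ell).
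\]
This property is preserved under uniform limits of $\psi$ on $\conv K$.

\begin{lem}[Maximum principle]\label{lem:max}
The set $H_N(\Sigma)$ obeys the maximum principle for every $\Sigma$-convex $\psi$. The set $H_N^*(\Sigma')$ obeys it for every $\psi$ which is $\diag(\kappa_1,\Sigma')$-convex for all large $\kappa_1$.
\end{lem}

\begin{proof}
We may absorb $\ell$ into $\psi$. By strict positivity and compactness,
\[
\sum_i\kappa_iD^2\psi(U_t)[\p_iU_t,\p_iU_t]\ge-2C\sum_i\kappa_i|\p_iW_t|^2
\]
with $C$ independent of the configuration. By It\^o's formula, $\psi(M_t)+C|m_t|^2$ is therefore a submartingale.

Let $A\in H_N(\Sigma)\cap D$ and take a sequence of configurations which defines $A$. Let $\tau$ be the exit time of $M$ from $D$, capped at $1$. Then
\[
\psi(M_0)\le\E\psi(M_\tau)+C\int|f|^2\gamma_\Sigma\,dx .
\]
On $\{\tau=1\}$ we have $M_\tau\in K\cap\overline D$. On $\{\tau<1\}$ we have $M_\tau\in\p D$, and \eqref{eq:mart} shows that the expectation of $s_N(\chi^\tau,f^\tau)$ on this event is at most $s_N(\chi,f)$. Along the sequence, the distance of $M_\tau$ from $H_N(\Sigma)$ thus tends to zero in probability. This proves the first claim. The second follows by letting $\kappa_1\to\infty$.
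\end{proof}

The next lemma passes to a finer scale. This costs one unit of $N$.

\begin{lem}[Representation]\label{lem:rep}
Let $N\ge1$. Every $A\in H_N(\Sigma)$ is the barycentre of a probability measure on $G_{N-1}$ under which $\alpha_2$ and $\beta$ are independent. Every $A\in H_N^*(\Sigma')$ is the barycentre of such a measure which also satisfies $\E[\alpha\,|\,\beta]=\alpha(A)$.
\end{lem}

\begin{proof}
Take a sequence of configurations which defines $A\in H_N(\Sigma)$, together with almost optimal parameters $\delta\to0$. We omit the index of the sequence.

\emph{Step 1: Choice of a scale.} Let $J:=\lfloor|\log\delta|^{1/2}\rfloor$ and $\lambda:=\delta^{1/J}$, so that $J\to\infty$ and $\lambda\to0$. Martingale increments are orthogonal and $M$ is bounded. Hence one of the scales $\rho=\delta\lambda^i$, $0\le i<J$, satisfies
\[
\E|M_{1-\lambda^2\rho^2}-M_{1-\rho^2}|^2\le C/J.
\]
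Put $t:=1-\rho^2$. Since $\rho\le\delta$, \eqref{eq:mart} gives $\E s_{N-1}(\chi^t,f^t)\to0$. By the choice of $\rho$, the difference $\chi^t*\gamma_{\lambda^2\Sigma}-M_t$ tends to zero in $L^2_{loc}$, in probability. Thus $\chi^t-M_t$ tends to zero weakly-$*$, in probability, and so $\dist(M_t,G_{N-1})\to0$ in probability. Any weak limit $\nu$ of the laws of $M_t$ is therefore supported on $G_{N-1}$. Its barycentre is $A$.

\emph{Step 2: Independence.} Write $B_t=(X_1,X')$ and note that $X_1$ and $X'$ are independent. Since $\rho\ge\delta^2$, the Cauchy--Schwarz inequality yields
\[
\E|\nabla W_t(B_t)|^2\le C\rho^{-2}\int|f|^2\gamma_\Sigma\,dx\to0 .
\]
By \eqref{eq:compat}, $\p_1\beta(U_t)$ and $\nabla'\alpha_2(U_t)$, evaluated at $B_t$, tend to zero in $L^2$. The Gaussian Poincar\'e inequality shows that, up to errors which vanish in $L^2$, $\beta(M_t)$ is a function of $X'$ and $\alpha_2(M_t)$ is a function of $X_1$. Hence $\alpha_2$ and $\beta$ are independent under $\nu$.

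\emph{Step 3: Long windows.} Up to errors which vanish in $L^2$, the gradient of $\E[\alpha_1(M_t)\,|\,X']$ with respect to $X'$ is $\E[\p_1y(U_t)(B_t)\,|\,X']$. A Gaussian integration by parts bounds this by $C_K\kappa_1^{-1/2}$, where $C_K$ depends only on $K$. Using the Poincar\'e inequality and Step 2 again, we obtain
\[
\Big|\int(\alpha-\alpha(A))\,g(\beta)\,d\nu\Big|\le C_K\Big(\frac{\operatorname{tr}\Sigma'}{\kappa_1}\Big)^{1/2}\sup|g|
\]
for all bounded continuous $g$. Independence is preserved under weak limits, so the second claim follows as $\kappa_1\to\infty$.
\end{proof}

\subsection{Localizing the control}
For each vertex $v$ we define the polygons
\begin{align*}
\Pi_v&:=\conv\Big(\{\alpha_u\}_u\cup\bigcup_{u\ne v}\hat S_u\Big),&Z_v&:=\conv(S_v\cup\hat S_v),\\
\Pi'_v&:=\conv\big(\{\beta_u\}_u\cup\{\hat\beta_{uw}:u\ne v\}\big),&\Delta_v&:=\conv\big(\{\beta_v\}\cup\{\hat\beta_{uv}\}_u\big),
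\end{align*}
where $Z_v$ is only used for non-terminal $v$. By \eqref{eq:corner}, the function $\alpha_v\cdot\alpha$ attains its maximum on $\Pi_v$ only at $\alpha_v$. The same holds for $\beta_v\cdot\beta$ on $\Pi_v'$ and $\beta_v$. If $v$ has a predecessor, then $\Delta_v$ is a segment or a triangle, and each segment $[\hat\beta_{uv},\beta_v]$ is a side of it.

\begin{lem}\label{lem:control}
Every matrix $[\alpha,\beta,y]$ in $H:=H^*_\infty(\Sigma')$, and hence every matrix in $G_N$, has the following properties. In (c) and (d) the vertex $v$ is non-terminal.
\begin{itemize}
\item[(a)] If $\beta\ne\beta_v$, then $\alpha\in\Pi_v$.
\item[(b)] If $\alpha=\alpha_v$, then $\beta\in\Delta_v$.
\item[(c)] If $\beta=\beta_v$, then $\alpha\in Z_v$.
\item[(d)] If $\beta\notin\Pi'_v$, then $\alpha=\alpha_w$ and $\beta\in\Delta_w$ for some successor $w$ of $v$.
\end{itemize}
\end{lem}

\begin{proof}
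\emph{Step 1: Products.} Let $g_1,g_2\ge0$ be smooth convex functions on $\R^2$ and $\psi=g_1(\alpha)g_2(\beta)$. By \eqref{eq:compat},
\[
\sum_i\kappa_iD^2\psi[\p_iA,\p_iA]\ge-C|\nabla'\alpha_1||\nabla'\beta|=-C|\p_1y||\nabla'\beta|,
\]
with $C$ independent of $\kappa_1$. For each $\eta>0$ the function $\psi+\eta|A|^2$ is therefore $\Sigma$-convex once $\kappa_1$ is large. By Lemma \ref{lem:max} and approximation, $H$ obeys the maximum principle for all products of non-negative convex functions of $\alpha$ and of $\beta$.

Taking $D=V$, we see that such a product vanishes on $H$ if it vanishes on $K$. By \eqref{eq:corner} and \eqref{eq:wells} this applies to
\begin{gather*}
\dist(\alpha,\Pi_v)\,|\beta-\beta_v|,\qquad(\alpha_v\cdot\alpha-1+\eta_0)_+\dist(\beta,\Delta_v),\\
\dist(\alpha,Z_v)\,(\beta_v\cdot\beta-1+\eta_0)_+,\qquad\dist(\alpha,S_v)\dist(\beta,\Pi'_v).
\end{gather*}
We obtain (a), (b), (c), and also that $\beta\notin\Pi'_v$ implies $\alpha\in S_v$. Together with (b), this gives (d) if $v$ has only one successor.

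\emph{Step 2: Two successors.} Let $w,w'$ be the successors of $v$. They have in-degree one, so $\Delta_w$ and $\Delta_{w'}$ are segments which meet only at $\beta_v\in\Pi'_v$. Let $P$ be the set of values of $\beta$ on those matrices in $H$ for which $\alpha$ lies in the relative interior of $S_v$. It remains to prove $P\subset\Pi'_v$.

Suppose that this fails. Then the compact convex set $\mathcal C:=\conv(\Pi'_v\cup\overline P)$ has an exposed point $\beta^*\in\overline P\setminus\Pi'_v$. By symmetry we may assume $\beta^*\notin\Delta_{w'}$. Choose an affine function $\ell(\beta)$ with $\ell(\beta^*)>0$ such that $\mathcal C\cap\{\ell\ge0\}$ is disjoint from $\Pi'_v\cup\Delta_{w'}$. Let $\lambda(\alpha)$ be affine with $\lambda(\alpha_w)=0$ and $\lambda(\alpha_{w'})=1$.

If $\ell>0$ at a point of $H$, then $\alpha\in S_v$ there, by Step 1. For small $\delta>0$ no point of $H$ has $\ell>0$ and $\lambda=1-\delta$. Otherwise such points would accumulate at a point with $\alpha=\alpha_{w'}$ and $\beta\in\mathcal C\cap\{\ell\ge0\}$, contradicting (b). Moreover, the wells with $\ell>0$ have $\lambda\in\{0,1\}$. The maximum principle for $\lambda_+\ell_+$ on $D=\{\lambda<1-\delta\}$ now shows that this product vanishes on $H\cap D$. Letting $\delta\to0$ gives $\ell\le0$ on $P$, which contradicts $\ell(\beta^*)>0$.
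\end{proof}

\subsection{Localizing the register}
For a set $Z$ of controls let $H|_Z$ denote the set of matrices in $H$ whose control lies in $Z$. We say that $H|_Z$ is a \emph{local face} at $A$ if there are affine functions $\ell_1,\ell_2$ such that, in a neighbourhood of $A$,
\[
\ell_1\le0\text{ on }H,\qquad\ell_2\le0\text{ on }H\cap\{\ell_1=0\},\qquad H|_Z=H\cap\{\ell_1=\ell_2=0\}.
\]

\begin{lem}\label{lem:face}
Let $Z'\subset Z$ be compact sets of controls, let $\phi$ be continuous and let $\eta>0$. Assume that $H$ obeys the maximum principle for $\phi+\eta|A|^2$ and that $H|_Z$ is a local face at each point of $H|_{Z\setminus Z'}$. Let $\mathcal S$ be the closure of $H|_{Z\setminus Z'}$. If $\phi\le0$ on $K|_Z$ and on $\mathcal S|_{Z'}$, then $\phi\le2\eta\max_K|A|^2$ on $\mathcal S$.
\end{lem}

\begin{proof}
Let $A_0$ maximize $\phi+2\eta|A|^2$ on $\mathcal S$. It suffices to show that $A_0\in K\cup\mathcal S|_{Z'}$. If this fails, let $D$ be a small ball around $A_0$ and put $\psi:=\phi+2\eta|A|^2-\eta|A-A_0|^2$. This function differs from $\phi+\eta|A|^2$ by an affine function, and $A_0$ is its only maximum point on $\mathcal S$. Apply the maximum principle on $D$ to $\psi+j_1\ell_1+j_2\ell_2$. Letting first $j_1\to\infty$ and then $j_2\to\infty$, we find $A_1\in\mathcal S\cap\p D$ with $\psi(A_1)\ge\psi(A_0)$. This is a contradiction.
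\end{proof}

For a vertex $v$ let $G_N(v)$ be the set of matrices in $G_N$ which have $\beta=\beta_v$ and the same height as $\alpha_v$. We define the compact convex, possibly empty, sets
\[
X^N_v:=\{y\in\R^2:\ [\alpha_v,\beta_v,y]\in\conv G_N(v)\}.
\]
They increase with $N$. If $v$ is terminal, then $X_v^N=\{y_v\}$, because $\beta_v\cdot\beta<1$ at all wells other than $[\alpha_v,\beta_v,y_v]$. If $v$ is non-terminal, then $X^0_v=\emptyset$, because $G_0=K$.

The following proposition is the key step of the lower bound.

\begin{prop}\label{prop:rec}
For $N\ge1$ we have
\begin{equation}\label{eq:rec}
\begin{aligned}
X_v^N&\subset\conv\bigcup_{v\to w}L_{vw}X_w^{N-1}&&\text{if $v$ is an OR vertex},\\
X_v^N&\subset\frac12\sum_{v\to w}L_{vw}X_w^{N-1}&&\text{if $v$ is an AND vertex}.
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
Fix $\sigma\in\R^2$. For each successor $w$ let $h_w\in\R$ be any upper bound for $\sigma\cdot L_{vw}y$ on $X_w^{N-1}$. It suffices to show that $\sigma\cdot y$ is bounded on $X_v^N$ by the maximum of the $h_w$ in the OR case, and by their average in the AND case. We apply Lemma \ref{lem:face} three times. Each time $H$ contains $G_N$ and $\eta>0$ is arbitrary, so that we obtain $\phi\le0$ on $G_N|_{Z\setminus Z'}$.

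\emph{Step 1: If $[\alpha_w,\beta_v,y]\in G_N$, then $\sigma\cdot y\le h_w$.}
Let $Z:=\{\alpha_w\}\times[\hat\beta_{vw},\beta_w]$ and $Z':=\{(\alpha_w,\beta_w)\}$. The subscripts $\parallel$ and $\perp$ denote components along and across $\beta_w-\beta_v$. Let $\tau$ be the affine function of $\beta_\parallel$ which equals $0$ at $\hat\beta_{vw}$ and $1$ at $\beta_w$. Let $\hat y$ be the projection of $y$ onto $\R e_{vw}$ along $\beta_w-\beta_v$. It depends only on $y_\perp$. With $\tilde\sigma:=L_{vw}^t\sigma$ we set
\[
\phi:=\tau\,(\tilde\sigma\cdot\hat y-h_w)+\tilde\sigma\cdot(y-\hat y).
\]
Then $\phi=\tilde\sigma\cdot y-h_w$ at $\beta_w$, and $\phi=\theta_{vw}(\sigma\cdot y-h_w)$ at $\beta_v$. By \eqref{eq:wells}, $\phi\le0$ on $K|_Z$.

The quadratic part of $\phi$ is a multiple of $\beta_\parallel y_\perp$. Let $\Sigma'$ have the eigenvalue $1$ in the parallel direction and $\kappa$ in the perpendicular one. By \eqref{eq:compat},
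\[
\sum_i\kappa_i\,\p_i\beta_\parallel\,\p_iy_\perp=\p_\parallel\beta_\parallel\,\p_\perp y_\parallel+\kappa\,\p_\parallel\beta_\perp\,\p_\perp y_\perp .
\]
Choosing first $\kappa$ and then $\Lambda$ large, we see that $\phi+\Lambda(\beta-\beta_w)_\perp^2+\eta|A|^2$ is $\Sigma$-convex for every $\kappa_1$. The added term with $\Lambda$ vanishes over $Z$. We take $H=H_N^*(\Sigma')$. Lemma \ref{lem:control}(a),(b) shows that $H|_Z$ is a local face away from $Z'$.

Let $A\in H|_{Z\setminus Z'}$ and consider its measure from Lemma \ref{lem:rep}. The event $\{\beta\ne\beta_w\}$ has positive probability, and on it $\alpha\in\Pi_w$. Since $\E[\alpha\,|\,\beta]=\alpha_w$ is an extreme point of $\Pi_w$, we have $\alpha=\alpha_w$ on this event. Hence $\beta\in\Delta_w$ almost surely. By independence, the height is almost surely that of $\alpha_w$. If $\beta(A)$ now tends to the vertex $\beta_w$ of $\Delta_w$, every weak limit of these measures is supported on $G_{N-1}(w)$. The points of $\mathcal S|_{Z'}$ therefore have $y\in X_w^{N-1}$, so $\phi\le0$ there. Lemma \ref{lem:face} proves the claim.

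\emph{Step 2: If $v$ has two successors $w,w'$ and $[(1-\lambda)\alpha_w+\lambda\alpha_{w'},\beta_v,y]\in G_N$ with $\lambda\in[0,1]$, then $\sigma\cdot y\le(1-\lambda)h_w+\lambda h_{w'}$.}
By Step 1 we may assume $0<\lambda<1$. Let $Z:=S_v\times\{\beta_v\}$, let $Z'$ consist of its two endpoints, and put
\[
\phi:=\sigma\cdot y-(1-\lambda)h_w-\lambda h_{w'},
\]
where $\lambda$ is regarded as an affine function of $\alpha$. As $\phi$ is affine, we can take $H=H^*_N(Id)$. There are no wells over $Z$. By Lemma \ref{lem:control}(d),(c), $H|_Z$ is a local face away from $Z'$.

Let $A\in H|_{Z\setminus Z'}$ and consider its measure. On $\{\beta\notin\Pi'_v\}$, Lemma \ref{lem:control}(d) shows that $\alpha$ is an endpoint of $S_v$ which is determined by $\beta$. Since $\E[\alpha\,|\,\beta]=\alpha(A)$ is not an endpoint, this event is null. Thus $\beta=\beta_v$ almost surely, as $\beta_v$ is an extreme point of $\Pi'_v$. It follows that $\alpha\in Z_v$, and then that $\alpha\in S_v$, because $S_v$ is a side of $Z_v$ which contains the mean. If $\alpha(A)$ tends to an endpoint, the measures concentrate over that endpoint. Step 1 then gives $\phi\le0$ on $\mathcal S|_{Z'}$, and Lemma \ref{lem:face} applies.

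\emph{Step 3: Conclusion.}
Let $Z:=Z_v\times\{\beta_v\}$ and $Z':=S_v\times\{\beta_v\}$. Let $\tau$ be the affine function of the height which equals $0$ on $\hat S_v$ and $1$ on $S_v$. We set
\[
\phi:=\tau\,(\sigma\cdot y-\max_wh_w)\quad\text{(OR case)},\qquad
\phi:=\tau\,\sigma\cdot y-\tau_wh_w-\tau_{w'}h_{w'}\quad\text{(AND case)}.
\]
Here $\tau_w,\tau_{w'}$ are the barycentric coordinates which belong to the vertices $\alpha_w,\alpha_{w'}$ of the triangle $Z_v$, so that $\tau=\tau_w+\tau_{w'}$. The function $\phi$ vanishes on $K|_Z$. By Steps 1 and 2 it is non-positive on $G_N|_{Z'}$.

The quadratic part of $\phi$ is a multiple of $\alpha_2\,\sigma\cdot y$. For $\Sigma=\diag(1,\kappa,\kappa)$, \eqref{eq:compat} gives
\[
\sum_i\kappa_i\,\p_i\alpha_2\,\p_i(\sigma\cdot y)=\p_1\alpha_2\ \sigma\cdot\nabla'\alpha_1 .
\]
Hence $\phi+\eta|A|^2$ is $\Sigma$-convex for large $\kappa$, and we take $H=H_N(\Sigma)$.

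Let $A\in H$ satisfy $\tau(A)\ne1$ and consider its measure. The event $\{\tau\ne1\}$ has positive probability, and on it $\beta\in\Pi'_v$ by Lemma \ref{lem:control}(d). By independence, $\beta\in\Pi'_v$ almost surely. Therefore $\beta_v\cdot\beta(A)\le1$. In the case of equality we have $\beta=\beta_v$ and $\alpha\in Z_v$ almost surely, so that $A\in H|_Z$. This shows that $H|_Z$ is a local face away from $Z'$. It also shows that the measures concentrate on $G_N|_{Z'}$ if $A\in H|_{Z\setminus Z'}$ and $\tau(A)\to1$. As $\phi$ is affine on $\{\tau=1\}$, we get $\phi\le0$ on $\mathcal S|_{Z'}$.

Lemma \ref{lem:face} and Lemma \ref{lem:control}(c) now yield $\phi\le0$ on $G_N(v)$. Since $\phi$ is affine at fixed height, the same holds on $\conv G_N(v)$. At $\alpha_v$ we have $\tau=\theta_0$, and $\tau_w=\tau_{w'}=\theta_0/2$ in the AND case. This is the required bound.
\end{proof}

\subsection{Following the computation}\label{sec:run}
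We return to the wells of Section \ref{sec:machine}.

\begin{prop}\label{prop:run}
If $F_k\in G_\infty$, then the machine does not reject $k$. If $F_k\in G_N$ with $N<\infty$, then the machine accepts $k$ after at most $N/2$ steps.
\end{prop}

\begin{proof}
We apply \eqref{eq:rec} along the paths of Lemma \ref{lem:refine} and use the monotonicity in $N$. This shows that \eqref{eq:rec} also holds for the vertices and arcs of the unrefined circuit. For these vertices and $\xi>0$ put
\[
g^N_v(\xi):=\sup_{y\in X_v^N}(\xi,1)\cdot y-\omega_v\xi^d\in[-\infty,\infty).
\]
We have $(cD_\mu)^t(\xi,1)=c\mu^{-d}(\mu\xi,1)$. Hence \eqref{eq:rec} and \eqref{eq:omega} give, for $N\ge1$,
\begin{equation}\label{eq:deficit}
g_v^N(\xi)\le\max_{v\to w}c\mu^{-d}g_w^{N-1}(\mu\xi)\quad\text{(OR)},\qquad
g_v^N(\xi)\le\frac12\sum_{v\to w}c\mu^{-d}g_w^{N-1}(\mu\xi)\quad\text{(AND)}.
\end{equation}
At the rejecting state $g_v^N<0$. At the other two terminal vertices \eqref{eq:curve} gives $g_v^N\le0$, with equality only at $\xi=1$.

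The sets $X_v^\infty$ are bounded and $d\ge2$. Thus the functions $g_v^\infty$ are bounded above, and they are negative for large $\xi$. Since $c\mu^{-d}<1$ on all arcs, \eqref{eq:deficit} excludes a positive value of $\sup_{v,\xi}g_v^\infty(\xi)$. Therefore $g_v^N\le g_v^\infty\le0$ everywhere.

Call $(v,\xi)$ \emph{tight at level $N$} if $g_v^N(\xi)=0$. If $v$ is non-terminal, this requires $N\ge1$. By \eqref{eq:deficit}, the pair $(w,\mu\xi)$ is then tight at level $N-1$ for some outgoing arc if $v$ is an OR vertex, and for both outgoing arcs if $v$ is an AND vertex.

Suppose that $(t_J,\xi)$ is tight. Each loop of the tester at least doubles $\xi$, so the chain of tight successors must reach $o$, where $\xi=1$. Hence $\xi\in\Xi_J$.

Now let $q$ be a non-halting state and let $(q,\xi)$ be tight at level $N$, with $\xi\in\Xi_I$. Then some transition $(q^*,\mu,J)$ of $q$ is tight, and so both $(t_J,\mu\xi)$ and $(q^*,\mu\xi)$ are tight at level $N-2$. By \eqref{eq:correct}, $(q^*,\mu\xi)$ is the next configuration of the machine.

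If $F_k\in G_N$, then $Y(2^{-k})\in X^N_{q_0}$, and $(q_0,2^{-k})$ is tight at level $N$ by \eqref{eq:curve}. All configurations of the run are then tight, and the level drops by two in each step. Since the rejecting state is never tight, both claims follow.
\end{proof}

\section{Upper-Bound Constructions: Proof of Theorems \ref{thm:main}--\ref{thm:frame}}\label{sec:upper}

\subsection{The laminate of a computation}
\begin{prop}\label{prop:lam}
If $R$ is large enough, the following holds for all $k$. If the machine does not reject $k$, then $F_k\in K^{rc}$. If it accepts $k$ after $T$ steps, then $F_k$ is a laminate of order at most $CT$, with $C$ independent of $k$.
\end{prop}

\begin{proof}
\emph{Step 1: Elementary splittings.} In the refined circuit, \eqref{eq:hats} gives
\begin{align*}
[\alpha_v,\beta_v,y]&=(1-\theta_0)[\hat a,\beta_v,y]+\theta_0[a,\beta_v,y],\\
[\tfrac12(\alpha_w+\alpha_{w'}),\beta_v,\tfrac12(y+y')]&=\tfrac12[\alpha_w,\beta_v,y]+\tfrac12[\alpha_{w'},\beta_v,y'],\\
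[\alpha_w,\beta_v,L_{vw}y]&=(1-\theta_{vw})[\alpha_w,\hat\beta_{vw},\hat y]+\theta_{vw}[\alpha_w,\beta_w,y].
\end{align*}
Here $w,w'$ are siblings, and $\hat y$ is the projection of $y$ onto $\R e_{vw}$ along $\beta_w-\beta_v$. All three splittings are rank-one. In the first, the two matrices differ only in the first column. In the second they differ only in the first row. In the third, both non-zero rows of their difference are parallel to $(0,\beta_w-\beta_v)$.

If $y$ ranges over a bounded set and $R$ is large, the matrices $[\hat a,\beta_v,y]$ and $[\alpha_w,\hat\beta_{vw},\hat y]$ belong to $K^{(2)}$, by \eqref{eq:wells}.

\emph{Step 2: Iteration.} Suppose that the machine does not reject $k$. We call the following pairs $(v,\xi)$ \emph{good}:
\begin{itemize}
\item the configurations $(q,\xi)$ of the run;
\item the transitions taken from them, with the same value of $\xi$;
\item the pairs $(t_J,\xi)$ with $\xi\in\Xi_J$, and the pair $(o,1)$.
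\end{itemize}
To a good pair we associate the matrix $A(v,\xi):=[\alpha_v,\beta_v,\omega_vY(\xi)]$. For terminal $v$ this is a well, since the machine empties its counters before accepting. A good OR pair has a good successor $(w,\mu\xi)$, and for a good AND pair both successors are good by \eqref{eq:correct}.

By \eqref{eq:curve} and \eqref{eq:omega}, the register $\omega_vY(\xi)$ equals $cD_\mu(\omega_wY(\mu\xi))$ in the OR case, and the average of the two such terms in the AND case. As $\xi\in(0,1]$, all registers along the corresponding refined paths are bounded independently of $k$. This fixes $R$. By Step 1, a bounded number of rank-one splittings decomposes each non-terminal $A(v,\xi)$ into wells and the matrices of good successors. The latter have total weight at most $\theta_0$.

Let $\psi$ be rank-one convex with $\psi\le0$ on $K$, and let $s<\infty$ be its supremum over the matrices of good pairs. Then $s\le\theta_0\max(s,0)$, so $s\le0$. Hence $F_k=A(q_0,2^{-k})\in K^{rc}$.

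If the machine accepts after $T$ steps, the sum of its counters never exceeds $T$, because they have to be emptied. A tester therefore reaches $o$ after at most $T+1$ arcs. Every branch of the decomposition thus ends after at most $3T+1$ arcs, which gives the bound on the order.
\end{proof}

We also need a standard energy bound. Sharper versions are known for specific wells \cite{RT21}, but the following one suffices.

\begin{lem}\label{lem:upper}
Let $K$ be compact and $F\in K^{(j)}$. Then $E_\epsilon(F)\le C(F,K)\,\epsilon^{\frac1{2j+1}}$ for $\epsilon\in(0,1)$.
\end{lem}

\begin{proof}
We show by induction that for each $\rho\in(0,1)$ there is a competitor with elastic energy at most $C\rho$ and $|D\chi|(\Omega)\le C\rho^{-2j}$. This is trivial for $j=0$. For $j\ge1$, take a simple laminate of period $\rho$ between two matrices of $K^{(j-1)}$, with mean $F$. Cut it off to $Fx$ in a $\rho$-neighbourhood of $\p\Omega$, keeping the gradient bounded.

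Consider the cubes of a grid of mesh $\rho^2$ on which the gradient is equal to one of the two matrices. They cover $\Omega$ up to a volume $C\rho$. On each of them we insert the rescaled competitor from the previous step, and on the remainder we let $\chi$ be a fixed well. This gives the claimed bounds. Finally, we choose $\rho=\epsilon^{1/(2j+1)}$.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $E_\epsilon(F_k)<\epsilon^a$ along a sequence $\epsilon\to0$. By Lemma \ref{lem:energy} and Proposition \ref{prop:run}, the machine then accepts $k$ after at most $N/2$ steps, for every integer $N>5/a$.

In case (i), the choice $a=6/T$, $N=T$ would give a contradiction. Hence $E_\epsilon(F_k)\ge\epsilon^{6/T}$ for small $\epsilon$. By Proposition \ref{prop:lam}, the order $j\ge1$ of $F_k$ is at most $CT$. Lemma \ref{lem:upper} gives the upper energy bound after enlarging $C$. Comparing it with the lower bound yields $2j+1\ge T/6$, and so $j\ge T/18$.

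In case (ii), the lower bound holds for every $a>0$, and $F_k\notin K^{lc}$ by Lemma \ref{lem:upper}. Proposition \ref{prop:lam} gives $F_k\in K^{rc}\subset K^{qc}$, so that $E_\epsilon(F_k)\to0$.

In case (iii), Proposition \ref{prop:run} gives $F_k\notin G_\infty$. By Lemma \ref{lem:energy}, the elastic energy has a positive infimum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undec}]
Let $\mathcal A,\mathcal B\subset\N_0$ be disjoint recursively enumerable sets which no decidable set separates. The sets of programs which halt with output $0$ and with output $1$ are an example. We apply Theorem \ref{thm:main} to the following machine. On the input $2k+1$ it accepts if $k\in\mathcal A$ and rejects if $k\in\mathcal B$. On the input $2k$ it accepts if the $k$-th Turing machine halts, and runs forever otherwise.

Let $\mathcal H$ be any of the three hulls. The set $\{k:F_{2k+1}\in\mathcal H\}$ contains $\mathcal A$ and is disjoint from $\mathcal B$, so it is undecidable. If $\mathcal H$ were semialgebraic, then $F^{-1}(\mathcal H)$ would be a finite union of points and intervals, and this set would be finite or cofinite. This proves (i).

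All matrices $F_{2k}$ lie in $K^{qc}$, and their energy decays algebraically exactly if the $k$-th Turing machine halts. This proves (ii). For the same reason, the running times on accepted inputs exceed any computable function infinitely often. Together with Theorem \ref{thm:main}(i), this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frame}]
The map $A\mapsto\widehat A$ is affine and preserves rank-one connections. Hence Proposition \ref{prop:lam} carries over, and Lemma \ref{lem:upper} applies.

For the lower bounds, write the points of $(0,1)^6$ as $(z,x)$. Let $(U,X)$ be a competitor with datum $\widehat{F_k}$ and elastic energy $\mathcal E\le1$. Write $X=Q\widehat\chi$ with $Q\in SO(6)$ and $\chi\in K$. The wells $SO(6)\widehat A$ are disjoint and compact, so $|D\chi|\le C|DX|$.

The mean of each diagonal entry $X_{jj}$ is at least $1-\mathcal E^{1/2}$. For $j\le3$ we have $X_{jj}=1-\frac12|Qe_j-e_j|^2$, and hence $\|Qe_j-e_j\|_{L^2}^2\le2\mathcal E^{1/2}$. For $j>3$ we have
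\[
X_{jj}\le1-\tfrac12|Qe_j-e_j|^2+C\sum_{i\le3}|Qe_i-e_i|,
\]
and hence $\|Qe_j-e_j\|_{L^2}^2\le C\mathcal E^{1/4}$. Altogether $\|\nabla U-\widehat\chi\|_{L^2}^2\le C\mathcal E^{1/4}$.

By Fubini's theorem and the slicing of $BV$ functions, there is a point $z$ for which $u:=(U_1,U_2,U_3)(z,\cdot)-z$ and $\chi(z,\cdot)$ form a three-dimensional competitor with datum $F_k$, elastic energy at most $C\mathcal E^{1/4}$ and total variation at most $C|DX|((0,1)^6)$. Lemma \ref{lem:energy} thus applies with $a/4$ in place of $a$. The proofs of Theorems \ref{thm:main} and \ref{thm:undec} now go through with different constants.
\end{proof}

\begin{thebibliography}{CMPP21}

\bibitem[AG18]{AG18} P.~Angulo and C.~Garc\'ia-Guti\'errez. The $2+1$ convex hull of a finite set. arXiv:1806.08447.

\bibitem[AH86]{AH86} R.~J. Aumann and S.~Hart. Bi-convexity and bi-martingales. \emph{Israel J. Math.} 54, 1986.

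\bibitem[BM03]{BM03} R.~Ba\~nuelos and P.~J. M\'endez-Hern\'andez. Space-time Brownian motion and the Beurling--Ahlfors transform. \emph{Indiana Univ. Math. J.} 52, 2003.

\bibitem[CM26]{CM26} S.~Conti and O.~Misiats. Scaling laws for linear-elastic two-variant martensitic phase transitions in general domains. arXiv:2611.04329.

\bibitem[CMPP21]{CMPP21} R.~Cardona, E.~Miranda, D.~Peralta-Salas and F.~Presas. Constructing Turing complete Euler flows in dimension 3. \emph{Proc. Natl. Acad. Sci. USA} 118, 2021.

\bibitem[CO09]{CO09} A.~Capella and F.~Otto. A rigidity result for a perturbation of the geometrically linear three-well problem. \emph{Comm. Pure Appl. Math.} 62, 2009.

\bibitem[CPW15]{CPW15} T.~S. Cubitt, D.~P\'erez-Garc\'ia and M.~M. Wolf. Undecidability of the spectral gap. \emph{Nature} 528, 2015.

\bibitem[FM09]{FM09} V.~Fran\v ek and J.~Matou\v sek. Computing $D$-convex hulls in the plane. \emph{Comput. Geom.} 42, 2009.

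\bibitem[HMR26]{HMR26} T.~Hofmann, L.~Machill and A.~R\"uland. On energy scaling laws for singular perturbation problems with three-well elastic $p$-energies without gauges. arXiv:2612.03823.

\bibitem[Kir03]{Kir03} B.~Kirchheim. \emph{Rigidity and geometry of microstructures}. Lecture Note 16, MPI MIS Leipzig, 2003.

\bibitem[KM94]{KM94} R.~V. Kohn and S.~M\"uller. Surface energy and microstructure in coherent phase transitions. \emph{Comm. Pure Appl. Math.} 47, 1994.

\bibitem[KM\v S03]{KMS03} B.~Kirchheim, S.~M\"uller and V.~\v Sver\'ak. Studying nonlinear pde by geometry in matrix space. In \emph{Geometric analysis and nonlinear partial differential equations}, Springer, 2003.

\bibitem[Lor01]{Lor01} A.~Lorent. An optimal scaling law for finite element approximations of a variational problem with non-trivial microstructure. \emph{M2AN Math. Model. Numer. Anal.} 35, 2001.

\bibitem[Mac26]{Mac26} L.~Machill. Sharper energy scaling bounds of the singularly perturbed Tartar square. arXiv:2611.09500.

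\bibitem[Min67]{Min67} M.~L. Minsky. \emph{Computation: finite and infinite machines}. Prentice-Hall, 1967.

\bibitem[MP98]{MP98} J.~Matou\v sek and P.~Plech\'a\v c. On functional separately convex hulls. \emph{Discrete Comput. Geom.} 19, 1998.

\bibitem[M\"ul99a]{Mu99a} S.~M\"uller. Rank-one convexity implies quasiconvexity on diagonal matrices. \emph{Internat. Math. Res. Notices}, 1999.

\bibitem[M\"ul99b]{Mu99b} S.~M\"uller. Variational models for microstructure and phase transitions. In \emph{Calculus of variations and geometric evolution problems}, Lecture Notes in Math. 1713, Springer, 1999.

\bibitem[RT21]{RT21} A.~R\"uland and A.~Tribuzio. On the energy scaling behaviour of singular perturbation models with prescribed Dirichlet data involving higher order laminates. arXiv:2110.15929.

\bibitem[RT22]{RT22} A.~R\"uland and A.~Tribuzio. On the energy scaling behaviour of a singularly perturbed Tartar square. \emph{Arch. Ration. Mech. Anal.} 243, 2022.

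\bibitem[RT23]{RT23} A.~R\"uland and A.~Tribuzio. On the scaling of the cubic-to-tetragonal phase transformation with displacement boundary conditions. arXiv:2306.05740.

\bibitem[\v Sve92]{Sv92} V.~\v Sver\'ak. Rank-one convexity does not imply quasiconvexity. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 120, 1992.

\bibitem[Sz\'e05]{Sze05} L.~Sz\'ekelyhidi, Jr. Rank-one convex hulls in $\R^{2\times2}$. \emph{Calc. Var. Partial Differential Equations} 22, 2005.

\end{thebibliography}

\end{document}
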